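\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Long mollifiers and the GUE hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farmer's $\theta=\infty$ conjecture predicts the mean square of the Riemann zeta function times a mollifier of any polynomial length. We prove that it follows from the Riemann hypothesis and the GUE hypothesis, and that the corresponding conjecture for all powers of $\zeta(s)$ is equivalent to these two hypotheses taken together.
\end{abstract}
\maketitle

\section{Introduction}
The standard approximation to $1/\zeta(s)$ by a Dirichlet polynomial is
\[
V_N(s):=\sum_{n\le N}\Big(1-\frac{\log n}{\log N}\Big)\frac{\mu(n)}{n^s}.
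\]
Assuming the Riemann hypothesis and a bound for the mean value of $|\zeta'(\rho)|^{-2}$, Bettin, Conrey and Farmer~\cite{BCF} proved that
\[
\frac1{2\pi}\int_{-\infty}^\infty|1-\zeta V_N(1/2+it)|^2\frac{dt}{\frac14+t^2}\sim\frac1{\log N}\sum_\rho\frac1{|\rho|^2},
\]
so that $V_N$ is asymptotically optimal for the Nyman-Beurling criterion. Their formula says that each fixed zero contributes $2\pi/\log N$ to the integral of $|1-\zeta V_N|^2$. If this remained true on average for zeros whose height is a power of $N$, we would have
\begin{equation}\label{far}
\lim_{T\to\infty}\frac1T\int_0^T|1-\zeta V_N(1/2+it)|^2\,dt=\frac1\theta,\qquad N=T^\theta.
\end{equation}

Levinson~\cite{Lev} obtained formulas of this kind for $\theta<\frac12$, and Conrey~\cite{Con} for $\theta<\frac47$. Farmer~\cite{F1} conjectured that they hold for every $\theta>0$. This is the $\theta=\infty$ conjecture. It led him to a conjecture on ratios of zeta functions which implies Montgomery's pair correlation conjecture~\cite{F2}, and Bettin and Gonek~\cite{BG} showed that it implies the Riemann hypothesis (see also~\cite{DWZ}). In the other direction, Radziwi\l\l~\cite{Rad} proved a lower bound of order $1/\theta$, and Conrey and Snaith~\cite{CS} derived the conjecture from the ratios conjecture of~\cite{CFZ}, which prescribes all the lower order terms with a power saving error and allows large shifts.

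We show here that the limiting local distribution of the zeros is already enough. Write $L=\log T$ and let $\gamma$ run over the ordinates of the non-trivial zeros, with multiplicity. By the \emph{GUE hypothesis} we mean that, for all continuous $f_1,\dots,f_r$ of compact support,
\begin{equation}\label{gue}
\lim_{T\to\infty}\frac1T\int_0^T\prod_{j=1}^r\sum_\gamma f_j\big((\gamma-t)L\big)\,dt=\E\prod_{j=1}^r\sum_{x}f_j(x),
\end{equation}
where $x$ runs over the determinantal process with kernel $\frac{\sin((x-y)/2)}{\pi(x-y)}$. Up to inclusion-exclusion, this is the convergence of all the correlation functions. No rate of convergence is assumed.

We consider mollifiers for every power of $\zeta(s)$, as in~\cite{CS}. Let $k\geq1$ be an integer, let $\zeta(s)^{-k}=\sum\mu_k(n)n^{-s}$ and $N=T^\theta$. For $a\in\C^k$ and a polynomial $P(u)$ divisible by $u^{k^2}$, put
\[
X_{a,P}(t):=\prod_{j=1}^k\zeta\Big(\frac12+\frac{a_j}L+it\Big)\sum_{n\le N}\frac{\mu_k(n)}{n^{1/2+it}}P\Big(1-\frac{\log n}{\log N}\Big).
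\]

\begin{theorem}\label{tz}
If the Riemann hypothesis and the GUE hypothesis are true, then~\eqref{far} holds for every $\theta>0$. More generally, for $k=1$ and every $\theta>0$, the average $\frac1T\int_0^TX_{a,P}\overline{X_{b,Q}}\,dt$ tends to
\begin{equation}\label{main}
P(1)\overline{Q(1)}+\frac1\theta\int_0^1e^{-(a+\bar b)v}\,dv\int_0^1(P'-\theta aP)(u)\,\overline{(Q'-\theta bQ)(u)}\,du.
\end{equation}
\end{theorem}

The constant~\eqref{main} comes from polynomials. If $Z(z)$ has $d$ simple zeros, all on the unit circle, and $W_N$ is the $N$-th Fej\'er mean of the Taylor series of $1/Z$, then the mean square of $1-ZW_N$ on the circle is asymptotic to $d/N$ as $N\to\infty$ \cite[Theorem~2]{BCF}. For the characteristic polynomial $Z(z)=\det(1-zU)$ of a random unitary matrix this is an identity. To state it, write $Z(z)^{-k}=\sum_jh^{(k)}_jz^j$, so that $W_N(z)=\sum_{j\le N}(1-\frac jN)h_j^{(1)}z^j$, and put
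\[
\mathcal X_{a,P}(U):=\prod_{i=1}^kZ(e^{-a_i/d})\sum_{0\le j\le\theta d}h^{(k)}_jP\Big(1-\frac j{\theta d}\Big).
\]

\begin{theorem}\label{tp}
For all positive integers $d$ and $N$ we have
\[
\int_{U(d)}\frac1{2\pi}\int_0^{2\pi}|1-ZW_N(e^{i\phi})|^2\,d\phi\,dU=\frac dN.
\]
For every $k$ and $\theta$, the average $\int_{U(d)}\mathcal X_{a,P}\overline{\mathcal X_{b,Q}}\,dU$ has a limit as $d\to\infty$. For $k=1$ this limit is~\eqref{main}.
\end{theorem}

Theorem~\ref{tp} is in substance contained in the known formulas for ratios of characteristic polynomials (see~\cite{BuG}). We prove it because the proof serves as a model for $\zeta(s)$. It also suggests a definition. We say that \emph{the $\theta=\infty$ conjecture holds for $\zeta^k$} if
\begin{equation}\label{conj}
\lim_{T\to\infty}\frac1T\int_0^TX_{a,P}\overline{X_{b,Q}}\,dt=\lim_{d\to\infty}\int_{U(d)}\mathcal X_{a,P}\overline{\mathcal X_{b,Q}}\,dU
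\end{equation}
for all $\theta>0$, all $a,b\in\C^k$ and all polynomials $P,Q$ divisible by $u^{k^2}$. The case $k=1$ is Farmer's conjecture. Theorem~\ref{tz} extends to all $k$, and in this form it has a converse.

\begin{theorem}\label{te}
The $\theta=\infty$ conjecture holds for $\zeta^k$ for every $k\ge1$ if and only if the Riemann hypothesis and the GUE hypothesis are both true. In that case each $X_{a,P}$ also has a limiting distribution, which is the same as that of $\mathcal X_{a,P}$.
\end{theorem}

A proof of the Riemann hypothesis has recently been announced (as reported in~\cite{Pin}). We do not use it, but if it is granted, Theorem~\ref{te} says that the conjectures on long mollifiers are a restatement of the GUE hypothesis. We do not prove the GUE hypothesis, and our method says nothing about the lower order terms or about the mean value of $|\zeta'(\rho)|^{-2}$.

The closest earlier result is due to Rodgers~\cite{Rod}, who showed that the two hypotheses determine the averages of products of ratios $\zeta(\frac12+\frac aL+it)/\zeta(\frac12+\frac zL+it)$ for fixed $a$ and $z$. The underlying random entire function is studied in~\cite{CNN,Sod}. Now $X_{a,P}$ is an integral of such ratios over an unbounded range of $z$, and the large values of $|z|$ cause two problems. First, because zeros may cluster, the Riemann hypothesis is not known to give a bound polynomial in $|z|$ for the moments of the ratio on a fixed vertical line. Second, even with the conjectured bound, Minkowski's inequality leads to a divergent integral. We deal with the first problem by letting the path of integration depend on $t$, adapting ideas of Maier and Montgomery~\cite{MM}, Soundararajan~\cite{S1,S2} and Harper~\cite{Har}. For the second we use the fact that the ratio is seldom large at two distant points at once, which saves a factor $|z|^{1/4}$ without any cancellation.

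\section{Polynomials}\label{sp}
In this section $\E$ is the average over $U(d)$, $\|\cdot\|_q$ is the corresponding $L^q$ norm,
\[
F(z):=Z(e^{-z/d}),\qquad G(z):=\log F(z)=-\sum_{j\ge1}\frac{\tr U^j}je^{-jz/d}\quad(\Re z>0),
\]
and we write $X_{a,P}$, or just $X$, for $\mathcal X_{a,P}$. In Section~\ref{sz} the same letters will refer to $\zeta(s)$, and the arguments are arranged so that they can be used again there. Implied constants may depend on $k$, on $\theta$, on a small parameter $\eps>0$ and on a bound for the shifts.

We call $P\in C^{k^2+1}[0,1]$ \emph{admissible} if it vanishes to order at least $k^2$ at $0$, and we write $\|P\|$ for its $C^{k^2+1}$ norm. The definition of $X$ makes sense for all such $P$. Extend $P$ to a function on $[0,\infty)$ supported in $[0,2]$ and of norm $O(\|P\|)$. Integration by parts gives
\begin{equation}\label{g}
g(z):=\theta e^{\theta z}\int_0^\infty P(u)e^{-\theta uz}\,du\ll\|P\|\frac{e^{\theta\Re z}}{|z|^{k^2+1}}\qquad(\Re z>0),
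\end{equation}
and by Laplace inversion, for $c>0$,
\begin{equation}\label{int}
X=\frac1{2\pi i}\int_{(c)}g(z)\frac{F(a_1)\cdots F(a_k)}{F(z)^k}\,dz.
\end{equation}

We need two facts about $F$. The zeros of $e^{z/2}F(z)$ are purely imaginary, and its modulus is an increasing function of $|\Re z|$, as one sees by writing it as a product of hyperbolic sines. Hence
\begin{equation}\label{mono}
|F(\alpha+iy)|\ll e^{\beta}|F(\beta+iy)|\qquad(|\alpha|\le\beta).
\end{equation}
Also, the Toeplitz determinants in the strong Szeg\H{o} theorem increase to their limit \cite[Chapter~6]{Sim}. That is, for exponentially decaying $c_j$,
\begin{equation}\label{szego}
\E\exp\Big(2\Re\sum_{j\ge1}c_j\tr U^j\Big)\le\exp\Big(\sum_{j\ge1}j|c_j|^2\Big).
\end{equation}
Throughout we put $\ell_Y:=\lceil\eps\log Y\rceil$.

\begin{lemma}\label{lp}
Let $R(z)=|F(a)/F(z)|^k$, where $a\in\C$ is bounded. If $Y$ is large, $|y|\le Y$ and $m_Y=\ell_Y$, then
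\begin{equation}\label{R}
\begin{split}
\|R(m_Y+iy)\|_2&\ll Y^{k^2+C\eps},\\
\Big\|\int_{-Y}^YR(m_Y+iy)\,dy\Big\|_2&\ll Y^{k^2+\frac34+C\eps},
\end{split}
\end{equation}
where $C$ depends only on $k$.
\end{lemma}
\begin{proof}
Let $\ell=\ell_Y$ and $y_0=\Im a$. By~\eqref{mono}, the product $R(\ell+iy)R(\ell+iy')$ is
\[
\ll e^{2k\ell}\exp\Big(2k\Re\big(G(\ell+iy_0)-\tfrac12G(\ell+iy)-\tfrac12G(\ell+iy')\big)\Big).
\]
We apply~\eqref{szego} together with the identity
\begin{equation}\label{par}
\big|u_0-\tfrac12u-\tfrac12u'\big|^2=\tfrac12|u-u_0|^2+\tfrac12|u'-u_0|^2-\tfrac14|u-u'|^2.
\end{equation}
This shows that the mean of the product is
\begin{equation}\label{two}
\ll e^{2k\ell}\exp\Big(\tfrac{k^2}2\Delta(y-y_0)+\tfrac{k^2}2\Delta(y'-y_0)-\tfrac{k^2}4\Delta(y-y')\Big),
\end{equation}
where
\[
\Delta(y):=\sum_{j\ge1}\frac{e^{-2j/d}}j|1-e^{-ijy/d}|^2=2\log\big(1+\operatorname{dist}(y,2\pi d\mathbb Z)\big)+O(1).
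\]
Let $Y'=\min(Y,d)$. For $|y|,|y'|\le Y$ the expression~\eqref{two} is
\[
\ll Y^{2k\eps}\,Y'^{\,2k^2}e^{-\Delta(y-y')/4}.
\]
Taking $y=y'$ gives the first bound. The second follows because the integral of $e^{-\Delta(y-y')/4}$ over $y$ and $y'$ is $O(Y^2Y'^{-1/2})$.
\end{proof}

For the zeta function $m_Y$ will be a random integer $m_Y\ge\ell_Y$, independent of $k$ and $a$, which satisfies~\eqref{R} and
\begin{equation}\label{m}
\E\big(e^{Bm_Y}1_{m_Y>\ell_Y}\big)\ll_BY^{-B}\qquad\text{for every }B>0.
\end{equation}
We allow for this in the next two proofs.

\begin{lemma}\label{lt}
Let $\eps$ be small in terms of $k$ and $\theta$, let $Y$ be large, and let $X_Y$ be the integral~\eqref{int} taken over the segment from $m_Y-iY$ to $m_Y+iY$. Then
\[
\|X-X_Y\|_2\ll\|P\|Y^{-1/8},\qquad\|X_Y\|_4\ll_Y\|P\|.
\]
In particular $\|X\|_2\ll\|P\|$, and $|X|^2$ is uniformly integrable.
\end{lemma}
\begin{proof}
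We may assume that $\|P\|=1$. Since $\prod_j|F(a_j)|\le\sum_j|F(a_j)|^k$, the integrand is bounded by a sum of $k$ terms $|g(z)|R(z)$, with $R$ as in Lemma~\ref{lp}. The bound for $\|X_Y\|_4$ follows from H\"older's inequality, \eqref{g}, \eqref{m}, and~\eqref{R} with $4k$ in place of $k$.

Let $Y_j=2^jY$ and $m_j=m_{Y_j}$. We move the line of integration to the path made of the segment defining $X_Y$, the vertical segments
\[
\Re z=m_j,\qquad Y_{j-1}\le|\Im z|\le Y_j\qquad(j\ge1),
\]
and the horizontal segments joining them. This is allowed by~\eqref{g}, since $1/F$ is bounded in $\Re z\ge1$. The $j$-th pair of vertical segments contributes
\[
\ll e^{\theta m_j}\,Y_j^{-k^2-1}\int_{-Y_j}^{Y_j}R(m_j+iy)\,dy.
\]
On a horizontal segment we use~\eqref{mono} to compare $R$ with its value at the left endpoint. Thus the segment at height $\pm Y_j$ contributes
\[
\ll e^{(\theta+k+1)(m_j+m_{j+1})}\,Y_j^{-k^2-1}\big(R(m_j\pm iY_j)+R(m_{j+1}\pm iY_j)\big).
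\]
On the event where $m_j=\ell_{Y_j}$ and $m_{j+1}=\ell_{Y_{j+1}}$, both expressions have $L^2$ norm $O(Y_j^{-1/4+C'\eps})$ by~\eqref{R}, with $C'$ depending only on $k$ and $\theta$. On the complement they have $L^2$ norm $O(Y_j^{-1})$, by H\"older's inequality, \eqref{m}, and~\eqref{R} with $2k$ in place of $k$. We take $C'\eps\le\frac18$ and sum over $j$.
\end{proof}

The first assertion of the next lemma is known~\cite{CNN}. We give a proof which also applies to $\zeta(s)$. Denote the zeros of $F$ by $ix$. For $\Re z>0$ we have
\begin{equation}\label{had}
\Re G'(z)=\sum_x\Re\frac1{z-ix}-\frac12,\qquad G''(z)=-\sum_x\frac1{(z-ix)^2}.
\end{equation}
By~\eqref{szego}, the variable $(\Re z)G'(z)$ is sub-Gaussian, uniformly in $z$ and $d$. In particular, for $q\ge1$ and $K\ge2$,
\begin{equation}\label{mom}
\|G'(1+iy)\|_q\ll_q1,\qquad\|G'(K)\|_2\ll1/K.
\end{equation}

\begin{lemma}\label{lc}
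As $d\to\infty$, the function $F(z)/F(1)$ converges in law, for the topology of locally uniform convergence, to an entire function with no zeros in $\Re z>0$. The pair $(X_{a,P},X_{b,Q})$ converges in law, together with its moments of order at most two.
\end{lemma}
\begin{proof}
For $f$ continuous and of compact support, the joint moments of the sums $\sum_xf(x)$ tend to the right side of~\eqref{gue}, by Dyson's theorem. By~\eqref{had} and~\eqref{mom}, the number of $x$ in any unit interval has bounded moments. Hence the joint moments also converge for continuous $f\ll(1+x^2)^{-1}$. For such $f$ we have $\sum_xf(x)\ll1+|G'(1)|$, so the limiting moments are sub-Gaussian and determine a law. Thus these sums converge jointly in law.

Now fix $z$ with $\Re z>0$. We have
\[
G(z)-G(1)=(z-1)G'(K)+\int_1^z\int_K^uG''(v)\,dv\,du.
\]
The first term is $O(1/K)$ in $L^2$. By~\eqref{had} the second is a sum $\sum_xf(x)$ of the above kind, with $f$ depending only on $z$ and $K$. Letting $d\to\infty$ and then $K\to\infty$, we see that the finite dimensional distributions of $F(z)/F(1)$ converge in $\Re z>0$.

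By~\eqref{had} we have $G(z)-G(1)\ll1+|G'(1)|$ on compact subsets of this half-plane. With~\eqref{mono} this gives
\[
\max_{|z|\le r}|F(z)/F(1)|\le\exp\big(O_r(1+|G'(1)|)\big),
\]
so the laws of $F/F(1)$ are tight by Montel's theorem. An entire function is determined by its values in $\Re z>0$, and therefore these laws converge. The limit takes the value $1$ at $z=1$, so by Hurwitz's theorem it has no zeros in $\Re z>0$.

Finally, the integral~\eqref{int} over the fixed segment from $\ell_Y-iY$ to $\ell_Y+iY$ is a functional of $F/F(1)$ which is continuous at every function without zeros in $\Re z>0$. It therefore converges in law, jointly for $(a,P)$ and $(b,Q)$. By~\eqref{m} it equals $X_Y$ outside an event of probability $O(1/Y)$. Letting $Y\to\infty$ and using Lemma~\ref{lt}, we obtain the convergence in law of the pair. The moments converge by uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tp}]
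The limit exists by Lemma~\ref{lc}. Let $k=1$. Then $h_j=h_j^{(1)}$ is the complete symmetric function of the eigenvalues, and $Z(u)=\sum_l(-u)^le_l$, where the $e_l$ are the elementary symmetric functions. For any finitely supported sequence $w_j$, Pieri's rule gives
\[
Z(u)\sum_{j\ge0}w_jh_j=w_0+\sum_{j\ge1}\sum_{l=0}^{d-1}(-u)^l(w_j-uw_{j-1})\,s_{(j,1^l)}.
\]
The Schur functions $s_{(j,1^l)}$ and the constant $1$ are orthonormal on $U(d)$. Taking $u=1$ and $w_j=\max(1-j/N,0)$, we find that $\E|1-ZW_N(1)|^2=d/N$, and the first assertion follows by rotation invariance.

For the last assertion we take $u=e^{-a/d}$, and $w_j=P(1-j/\theta d)$ for $j\le\theta d$ and $w_j=0$ otherwise. Then
\[
w_j-uw_{j-1}=-\frac1{\theta d}(P'-\theta aP)\Big(1-\frac j{\theta d}\Big)+O(d^{-2})\qquad(1\le j\le\theta d),
\]
and the one remaining term is $O(1/d)$. The sums over $j$ and $l$ in $\E X_{a,P}\overline{X_{b,Q}}$ are therefore Riemann sums for the two integrals in~\eqref{main}.
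\end{proof}

\section{The Riemann zeta-function}\label{sz}
We assume the Riemann hypothesis until the proof of Theorem~\ref{te}. From now on $T$ is large, $\E$ is the average over $\sqrt T\le t\le T$, and
\[
F(z):=\zeta\Big(\frac12+it+\frac zL\Big),\qquad G(z):=\log F(z).
\]
The non-trivial zeros correspond to $z=ix$ with $x=(\gamma-t)L$. Formula~\eqref{int} holds with $c=L$. Inequality~\eqref{mono} holds for $\beta\le L$ and $|y|\le T^{1/3}$, by Stirling's formula and the fact that $|\xi(\sigma+i\tau)|$ increases with $|\sigma-\frac12|$.

We recall Littlewood's bounds \cite[\S14.2]{Tit}. For fixed $\delta,\delta'>0$ we have $1/\zeta(\sigma+i\tau)\ll(2+|\tau|)^\delta$ if $\sigma\ge\frac12+\delta'$, and $\zeta(\sigma+i\tau)\ll(2+|\tau|)^\delta$ if $\sigma\ge\frac12-\frac\delta2$, away from the pole. Moving the line in~\eqref{int}, we deduce that $X\ll_\delta T^\delta$ for $|t|\le2T$. Hence the range $0\le t\le\sqrt T$ is negligible in~\eqref{conj}, and translating $t$ by at most $T^{1/3}$ changes $\|X\|_2$ by $o(1)$. The same remarks apply to all moments of the sums in~\eqref{gue} and of the derivatives of $G$ at $1$, since these quantities are $O(L)$.

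Our main task is to prove the analogue of Lemma~\ref{lp}. The following standard estimate takes the place of~\eqref{szego}.

\begin{lemma}\label{lm}
Let $D=\sum_{n\le T^\eta}c(n)n^{-1/2-it}$, where $c(n)$ is supported on prime powers and $|c(n)|\le B$, and let $v=\sum_p|c(p)|^2/p$. If $r$ is a positive integer with $r\eta\le1$, then
\[
\E|D|^{2r}\le\big(C_B\,r(1+v)\big)^r,\qquad\E\big(e^{2\Re D}1_{|D|\le r/10}\big)\ll_Be^v.
\]
\end{lemma}
\begin{proof}
We use the mean value theorem $\E|\sum_{n\le T}b_nn^{-it}|^2\ll\sum|b_n|^2$. Applied to $D^r$, it allows us to replace the $p^{-it}$ by independent variables uniform on the unit circle. Then $D$ is a sum of independent terms of mean zero, bounded by $|c(p)|p^{-1/2}+O_B(1/p)$, and the first bound follows from Hoeffding's inequality.

If $|D|\le r/10$, then $|e^D|\ll|\sum_{j\le r}D^j/j!|$. The last sum has the form $\sum_{n\le T}q(n)n^{-1/2-it}$ with $|q(n)|\le f(n)$, where $\sum f(n)n^{-s}=\exp\sum|c(n)|n^{-s}$. Its mean square is therefore
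\[
\ll\sum_n\frac{f(n)^2}n=\prod_p\Big(1+\frac{|c(p)|^2}p+O_B(p^{-2})\Big)\ll_Be^v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lz}
Let $Y$ be large and $Y\le T^{1/3}$. There is an integer $m_Y=m_Y(t)$, independent of $k$ and $a$, with $\ell_Y\le m_Y\le L/2$, for which~\eqref{R} and~\eqref{m} hold. Moreover $G'(m_Y)\ll1$.
\end{lemma}
\begin{proof}
Let $2\le\ell\le L/2$, $w=T^{1/\ell}$ and $\sigma_1=\frac12+\frac\ell L$, and put
\[
\Lambda_w(n)=\Lambda(n)\min\Big(1,\frac{\log(w^2/n)}{\log w}\Big)\qquad(n<w^2).
\]
Selberg's formula \cite[\S14.21]{Tit} states that, for $\sigma\ge\sigma_1$ and $4\le w\le\tau^2$,
\begin{equation}\label{sel}
\frac{\zeta'}\zeta(\sigma+i\tau)=-\sum_{n<w^2}\frac{\Lambda_w(n)}{n^{\sigma+i\tau}}+O\bigg(w^{\frac12-\sigma}\Big(\Big|\sum_{n<w^2}\frac{\Lambda_w(n)}{n^{\sigma_1+i\tau}}\Big|+\log\tau\Big)\bigg).
\end{equation}
We take $\tau=t+y/L$ with $|y|\le Y$, and define
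\[
D_\ell(y)=\sum_{n<w^2}\frac{\Lambda_w(n)}{n^{\sigma_1+i\tau}\log n},\qquad E_\ell(y)=\sum_{n<w^2}\frac{\Lambda_w(n)}{n^{\sigma_1+i\tau}\log w}.
\]
From~\eqref{sel} and its integral over $\sigma\ge\sigma_1$ we obtain, with absolute constants,
\begin{equation}\label{log}
G'(\ell+iy)\ll1+\frac{|E_\ell(y)|}\ell,\qquad G(\ell+iy)=D_\ell(y)+O(|E_\ell(y)|+\ell).
\end{equation}
Let $S_\ell(y)$ be the part of $D_\ell(y)$ with $n\le T^{1/\ell^2}$. We say that $\ell$ is \emph{good} for $t$ if the three functions
\begin{equation}\label{three}
\frac{E_\ell(y)}\ell,\qquad\frac{D_\ell(y)-S_\ell(y)}\ell,\qquad\frac{S_\ell(y)-S_\ell(0)}{\ell^{3/2}}
\end{equation}
have modulus at most $1$ for all $|y|\le Y$, and we let $m_Y$ be the least good integer $\ell\ge\ell_Y$. It exists, because for $\ell=\lfloor L/2\rfloor$ the sums have boundedly many terms. By~\eqref{log} we have $G'(m_Y)\ll1$.

The role of $\Delta$ is now played by
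\begin{equation}\label{del}
\begin{split}
\Delta(y)&:=\sum_{p\le T}\frac{|1-p^{-iy/L}|^2}p=2\log\frac L{|\zeta(1+\frac{1+iy}L)|}+O(1)\\
&\phantom{:}=2\log\min(1+|y|,L)+O\big(\log\log(3+|y|/L)\big),
\end{split}
\end{equation}
where we used the classical bounds for $\zeta^{\pm1}$ to the right of the $1$-line.

We first prove~\eqref{m}. Let $\ell\ge\ell_Y$, so that $\ell$ is large and $Y\le e^{\ell/\eps}$. For the numerators in~\eqref{three}, the quantity $v$ of Lemma~\ref{lm} is respectively $O(1)$, $O(\log\ell)$ and at most $\Delta(y)\ll\ell$. The bounds $O(1)$, $O(\log\ell)$ and $O(\ell)$ also hold for their derivatives in $y$. So if $H$ is one of the functions~\eqref{three} and $r=\lfloor\ell/2\rfloor$, then
\[
\E|H(y)|^{2r}+\E|H'(y)|^{2r}\le\Big(\frac{C_\eps\log\ell}\ell\Big)^r.
\]
Since
\[
\max_{|y|\le Y}|H(y)|^{2r}\le|H(0)|^{2r}+2r\int_{-Y}^Y|H(y)|^{2r-1}|H'(y)|\,dy,
\]
H\"older's and Markov's inequalities show that
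\begin{equation}\label{bad}
\E\,1_{m_Y>\ell}\le\E\,1_{\ell\text{ is not good}}\ll\ell e^{\ell/\eps}\Big(\frac{C_\eps\log\ell}\ell\Big)^r\ll\ell^{-\ell/3}.
\end{equation}
This decays faster than any exponential, and~\eqref{m} follows.

We turn to~\eqref{R}. Let $y_0=\Im a$ and $|y|,|y'|\le Y$. In the rest of the proof $C$ denotes various constants depending only on $k$. If $\ell\geq\ell_Y$ is good, then~\eqref{mono} and~\eqref{log} give
\[
R(\ell+iy)R(\ell+iy')\ll e^{C\ell}e^{2\Re D},\qquad D=k\big(S_\ell(y_0)-\tfrac12S_\ell(y)-\tfrac12S_\ell(y')\big),
\]
and $|D|\le2k\ell^{3/2}\le\ell^2/10$. We apply the second bound of Lemma~\ref{lm} with $r=\ell^2$. To bound $v$ we extend the sum to all $p\le T$, by positivity, and then use~\eqref{par}. This gives
\[
v\le\tfrac{k^2}2\Delta(y-y_0)+\tfrac{k^2}2\Delta(y'-y_0)-\tfrac{k^2}4\Delta(y-y').
\]
Writing $Y'=\min(Y,L)$, we deduce from~\eqref{del} that
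\[
e^v\ll\frac{Y'^{\,2k^2}\log^C(5Y/Y')}{\min(1+|y-y'|,L)^{1/2}}\ll\frac{Y^{2k^2}}{(1+|y-y'|)^{1/2}}.
\]
Thus
\begin{equation}\label{key}
\E\big(1_{m_Y=\ell}\,R(\ell+iy)R(\ell+iy')\big)\ll\frac{e^{C\ell}\,Y^{2k^2}}{(1+|y-y'|)^{1/2}}.
\end{equation}
Taking $y=y'$, or integrating over $y$ and $y'$, we see that the event $m_Y=\ell_Y$ makes an acceptable contribution to both bounds in~\eqref{R}. For the other values of $m_Y$ we use the Cauchy-Schwarz inequality, \eqref{bad}, and~\eqref{key} with $2k$ in place of $k$. We obtain
\[
\E\big(1_{m_Y>\ell_Y}R(m_Y+iy)^2\big)\ll\sum_{\ell\ge\ell_Y}\ell^{-\ell/6}e^{C\ell}\,Y^{4k^2}\ll1,
\]
which is also acceptable.
\end{proof}

\begin{lemma}\label{lf}
Lemma~\ref{lt} holds for the zeta function when $Y\le T^{1/3}$, and~\eqref{mom} holds when $|y|\le T^{1/3}$ and $K\le L$. If the GUE hypothesis is also true, then Lemma~\ref{lc} holds as $T\to\infty$, with the same limits as for $U(d)$.
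\end{lemma}
\begin{proof}
In the proof of Lemma~\ref{lt} we use Lemma~\ref{lz} in place of Lemma~\ref{lp}. The only change is that we stop at the largest $J$ with $Y_J\le T^{1/3}$ and prolong the last vertical segments to infinity. On these rays $\Re z=m_J\ge\eps L/4$ and $|z|\gg T^{1/3}$, so Littlewood's bounds justify the shift and give $R(z)\ll|z|^{1/2}$. The rays contribute $O(e^{\theta m_J}Y_J^{-1/2})$, which is acceptable by~\eqref{m}.

By the Hadamard product, \eqref{had} holds for $\Re z>0$ and $|z|\le L$ with two changes. The constant $\frac12$ becomes $\frac{\log t}{2L}+O(1/L)$, and the second formula has an error $O(L^{-2})$. Both changes tend to $0$ in every $L^q$ norm.

Let $m=m_Y$ for one fixed large $Y$. Since $G'(m)\ll1$, we have $\sum_xm/(m^2+x^2)\ll1$. Hence $G''(u)\ll m/u^2$ for $1\le u\le m$, and so $G'(1)\ll m$. By~\eqref{m} this proves the first bound in~\eqref{mom} for $y=0$, and the general case follows by translating $t$. For the second bound, \eqref{sel} with $\ell=2$ and the mean value theorem give
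\[
\|G'(K)\|_2^2\ll\frac1{L^2}\sum_n\frac{\Lambda(n)^2}{n^{1+2K/L}}+e^{-K}\ll\frac1{K^2}.
\]

The zeros with $|x|>T^{1/3}$ contribute $o(1)$ to $\sum_x(1+x^2)^{-1}$, by the Riemann-von Mangoldt formula. The proof of Lemma~\ref{lc} now applies with~\eqref{gue} in place of Dyson's theorem. (The pole of $F$ is at distance at least $\sqrt T$ from the origin and plays no part.) Each limit in that proof is determined by the right side of~\eqref{gue}, so the limits are the same as for $U(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tz}]
The second assertion follows from Lemma~\ref{lf} and Theorem~\ref{tp}. For $a=0$ and $P(u)=u$ it gives $\E|\zeta V_N|^2\to1+1/\theta$. Lemma~\ref{lf} also gives $\E\,\zeta V_N\to1$, since $\mathcal X_{0,P}$ has mean $P(1)=1$. Expanding the square, we obtain~\eqref{far}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te}]
By Lemma~\ref{lf}, the two hypotheses imply~\eqref{conj} and the statement on limiting distributions. Conversely, assume~\eqref{conj} for all $k$.

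The Riemann hypothesis follows as in~\cite{BG}. The case $k=1$ gives $\int_0^T|\zeta V_N|^2\,dt\ll T=N^{1/\theta}$ for every $\theta$. Since $\zeta(\frac12+it)\ne0$ on $[0,1]$, it follows that $\int_0^1|V_N(\frac12+it)|\,dt\ll_\delta N^\delta$ for every $\delta>0$. So for almost all $t\in[0,1]$ the integral in
\[
\int_1^\infty V_N(\tfrac12+it)\log N\,\frac{dN}{N^{u+1}}=\frac1{u^2\zeta(\frac12+it+u)}\qquad(\Re u>\tfrac12)
\]
converges absolutely for $\Re u>0$, and $\zeta(s)$ has no zeros in $\Re s>\frac12$.

We may therefore use the first assertion of Lemma~\ref{lf}. Admissible polynomials are dense among admissible functions and $\|X\|_2\ll\|P\|$, so~\eqref{conj} holds for all admissible $P$ and $Q$. The averages in~\eqref{conj} are holomorphic in $(a,\bar b)$ and locally bounded, so by Vitali's theorem~\eqref{conj} may be differentiated in the shifts.

Let $\Pi(z)$ be a product, possibly empty, of derivatives $G^{(j)}(z)$ with $j\ge1$. We shall approximate $\Pi(1)$ by mollified quantities. For every large $k$ we can write $\Pi=\Phi/F^k$, where $\Phi(z)$ is a linear combination of partial derivatives of $F(a_1)\cdots F(a_k)$ at $a_1=\dots=a_k=z$. Let $\omega$ have integral $1$ and a smooth Fourier transform $\int\omega(y)e^{-iuy}\,dy$ supported in $[-1,1]$. For fixed $\lambda\ge1$ put
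\[
\Pi_\lambda:=\int_\R\omega(y)\,\Pi(1+iy/\lambda)\,dy.
\]
By~\eqref{had} and~\eqref{mom}, both $\Pi(1+iy)$ and $\Pi'(1+iy)$ are bounded in $L^2$ for $|y|\le T^{1/3}$. For larger $|y|$ they are bounded by a power of $|y|$. Hence
\begin{equation}\label{app}
\|\Pi_\lambda-\Pi(1)\|_2\ll1/\lambda+o(1).
\end{equation}

Let $\chi$ be smooth, equal to $1$ on $[0,\lambda]$ and to $0$ on $[2\lambda,\infty)$, and put
\[
M(z):=\sum_n\frac{\mu_k(n)}{n^{1/2+it+z/L}}\,\chi\Big(\frac{\log n}L\Big).
\]
For fixed $z$ this is a mollifier with $\theta=3\lambda$ and an admissible $P$. We claim that
\begin{equation}\label{rep}
\Pi_\lambda=\int_\R\omega(y)\,(\Phi M)(1+iy/\lambda)\,dy+O(1/T).
\end{equation}
Indeed, $\omega$ is entire and $\omega(y)\ll_Be^{|\Im y|}(1+|y|)^{-B}$ for every $B$. Regard both sides as integrals in $z=1+iy/\lambda$ and move them to $\Re z=L$. The pole at $z=L/2-itL$ contributes $O(1/T)$, because $t\ge\sqrt T$. On the new line $\Pi$ and $\Phi M$ are absolutely convergent Dirichlet series whose coefficients agree for $n\le T^\lambda$, and the terms with $n>T^\lambda$ integrate to zero. This proves~\eqref{rep}.

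Now $(\Phi M)(1+iy)$ is obtained from $(\Phi M)(1)$ by translating $t$ by $y/L$. By Lemma~\ref{lf} and Cauchy's formula it is therefore bounded in $L^2$ for $|y|\le T^{1/3}$, and it is trivially bounded by a power of $|y|$ beyond that range. These bounds, as well as~\eqref{app} and~\eqref{rep}, also hold for $U(d)$, where there is no pole and translation becomes rotation of $U$.

Take two products $\Pi$ and $\widetilde\Pi$, with a common $k$. By~\eqref{rep}, \eqref{conj} and dominated convergence, $\E\,\Pi_\lambda\overline{\widetilde\Pi_\lambda}$ has the same limit for $\zeta(s)$ as for $U(d)$. Letting $\lambda\to\infty$ in~\eqref{app}, we conclude that all the joint moments of the $G^{(j)}(1)$, $j\geq1$, and their conjugates have the same limits in the two settings.

It remains to pass to the zeros. By~\eqref{had} and its derivatives, for each $j\in\mathbb Z$ the sum
\[
\sum_x\frac1{1+x^2}\Big(\frac{1+ix}{1-ix}\Big)^j
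\]
is a linear combination of $1$, the derivatives of $G$ at $1$ and their conjugates. The coefficients are the same in the two settings, and for $\zeta(s)$ there is an error which tends to $0$ in every $L^q$ norm. By Weierstrass's theorem, for every continuous $f$ of compact support and every $\delta>0$, some linear combination of these summands differs from $f(x)$ by at most $\delta/(1+x^2)$. Since $\sum_x(1+x^2)^{-1}$ has bounded moments, the joint moments of the sums $\sum_xf(x)$ have the same limits for $\zeta(s)$ as for $U(d)$. By Dyson's theorem, this is~\eqref{gue}.
\end{proof}

\end{document}
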